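\documentclass{amsproc}
\usepackage{amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A Schwarzian field theory for $SL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60J65, 81T08; Secondary 60B15, 37K10}
\keywords{Convex curves, Generalized Inverse Gaussian distributions, Higher-spin gravity, Matsumoto--Yor theorem, Schwarzian field theory, Whittaker functions}

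\begin{abstract}
For every $n\ge2$ we construct the Schwarzian field theory of $SL_n(\R)$, which is the boundary theory of higher-spin Jackiw--Teitelboim gravity. It is a measure on closed convex curves in $\R\mathbb{P}^{n-1}$, characterized by a local Gibbs property. We prove the formula predicted in physics for its partition function, compute the correlation functions of non-crossing Wilson lines, and find the minimum of the action. The construction closes up a random walk on triangular matrices whose increments are of Generalized Inverse Gaussian type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and literature}

Fix $n\ge2$ and $\beta>0$, and put $\eps:=(-1)^{n-1}$. Let $\mathcal{L}_\beta$ be the set of operators
\begin{equation}\label{L}
L=\partial^n+q\,\partial^{n-2}+q_3\,\partial^{n-3}+\dots+q_n
\end{equation}
with smooth real $\beta$-periodic coefficients and the following two properties. Every solution of $Ly=0$ satisfies $y(t+\beta)=\eps y(t)$, and no nonzero solution has $n$ zeros in $[0,\beta)$, counted with multiplicity. A basis of solutions then parametrizes a closed convex curve in $\R\mathbb{P}^{n-1}$. The set $\mathcal{L}_\beta$ is a symplectic leaf of the Adler--Gelfand--Dickey bracket \cite{KO}, known as the vacuum orbit of the $W_n$-algebra. The \emph{Schwarzian field theory of $SL_n$} is the formal measure
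\begin{equation}\label{formal}
\exp\Big(\int_0^\beta q(t)\,dt\Big)\,\mathcal{D}L ,
\end{equation}
where $\mathcal{D}L$ stands for the symplectic volume of $\mathcal{L}_\beta$.

For $n=2$ the leaf is $\mathrm{Diff}(S^1)/PSL_2(\R)$, and \eqref{formal} is the theory that describes Jackiw--Teitelboim gravity on the disk and the SYK model at low energy. Its partition function was predicted by Stanford and Witten \cite{SW}, and its correlation functions by Mertens, Turiaci and Verlinde \cite{MTV}. Bauerschmidt, Losev and Wildemann \cite{BLW} constructed the measure along the lines of \cite{BS}, characterized it and computed its mass. Losev \cite{Losev} proved the formulas for non-crossing correlations. More recently Goncharov and Sun \cite{GSun} related this measure to their exponential volumes of moduli spaces.

For $n\ge3$, \eqref{formal} is the boundary theory of higher-spin Jackiw--Teitelboim gravity. One-loop, character and localization arguments \cite{GGS,Datta,Kruthoff,GGPPS} predict that its total mass is, in the present units,
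\begin{equation}\label{prediction}
\mathcal{Z}(\beta)=\mathrm{const}\cdot\beta^{-\frac{n^2-1}{2}}\exp\Big(\frac{\pi^2n(n^2-1)}{6\beta}\Big).
\end{equation}
To our knowledge the measure has not been constructed, nor \eqref{prediction} proved, for any $n\ge3$. The method of \cite{BLW} uses a global coordinate on the group $\mathrm{Diff}(S^1)$, which acts transitively on the leaf only when $n=2$. What remains in higher rank is the Miura factorization
\begin{equation}\label{Miura}
L=(\partial-\dot X_n)\cdots(\partial-\dot X_1),\qquad -q=\tfrac12|\dot X|^2+\rho\cdot\ddot X,\qquad \rho_j:=\tfrac{n+1}{2}-j .
\end{equation}
In the variable $\dot X$ the bracket has constant coefficients \cite{KW}, so $X$ should be a Brownian motion up to boundary terms. However, a real factorization is only local. If it existed on the whole line, no nonzero solution could vanish $n$ times.

We get round this with the idea of H\'erent's discrete-time version \cite{Herent} of the Matsumoto--Yor theorem \cite{MY}. Consider the matrices $\left(\begin{smallmatrix}y_j&0\\1&1/y_j\end{smallmatrix}\right)$, and let $\left(\begin{smallmatrix}x_m&0\\z_m&1/x_m\end{smallmatrix}\right)$ be the product of the first $m$ of them. Lemma 3.1 of \cite{Herent} is the identity
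\begin{equation}\label{HerentId}
\sum_{j=1}^{m}\Big(y_j+\frac1{y_j}\Big)=\frac1{z_m}\Big(x_m+\frac1{x_m}\Big)+\sum_{j=1}^{m-1}\frac{z_j^2+z_{j+1}^2+1}{z_jz_{j+1}} .
\end{equation}
It shows that the corner $(z_m)$ is a Markov chain when the $y_j$ have Generalized Inverse Gaussian (GIG) laws. The walk can then be reconstructed from this chain.

\subsection{Contributions of this work}

We read the last sum in \eqref{HerentId} as the energy of a closed polygon. This energy does not depend on the triangular form of the matrices, nor on the vertex at which the walk starts. The same holds for $SL_n$, and it allows us to glue the local Brownian motions of \eqref{Miura} around the circle.

We take as the meaning of \eqref{formal} the following Gibbs property: given the curve outside an interval, the variable $X$ inside it is a Brownian motion conditioned to match the boundary data. We prove that a measure with this property exists and is unique up to a constant factor (Theorems \ref{existence} and \ref{uniqueness}). It is invariant under $SL_n(\R)$ and under rotations of the circle. Its quotient $\cM_\beta$ by $SL_n(\R)$ is finite, with the mass predicted in \eqref{prediction} (Theorem \ref{partition}).

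We then give spectral formulas for the correlations of non-crossing Wilson lines (Theorem \ref{correlations}). For the fundamental line, the vertex factor is a product of $n^2$ Gamma functions. For $n=2$ our measure is that of \cite{BLW} (Corollary \ref{rankone}). Last, we prove the sharp inequality
$$\beta\int_0^\beta q(t)\,dt\le\frac{\pi^2n(n^2-1)}{6}\qquad(L\in\mathcal{L}_\beta),$$
with equality only for the rational normal curve (Theorem \ref{energy}). So the exponent in \eqref{prediction} is the maximum of the exponent in \eqref{formal}.

Several tools are borrowed. Positive configurations of flags are those of Fock and Goncharov \cite{FG}. The potential of a matrix is due to Givental \cite{Givental} and to Berenstein and Kazhdan \cite{BK}, and that of a polygon to Goncharov and Shen \cite{GShen}. Brownian motion on triangular matrices and its path transforms are studied in \cite{BBO,OC,Chhaibi}. For $n=2$, formulas of the type \eqref{loop} appear in the physics literature \cite{Yang,KS}.

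\subsection{Organization of the paper}

Section 2 contains the deterministic facts on flags and arcs. In section 3 we build a measure on arcs that does not depend on the Miura factorization, and we derive the discrete-time Matsumoto--Yor property. In section 4 we construct and characterize the measure on closed curves. Section 5 gives the reconstruction theorem and the partition function, and section 6 the correlation functions. Section 7 treats smooth curves and the minimum of the action. The appendix states the results on Whittaker functions that we quote, and a lemma on quotient measures.

\section{Preliminaries}

\subsection{Positive configurations of flags}

Let $G:=SL_n(\R)$, and let $N$ and $U$ be its upper and lower unipotent subgroups. We identify $\fa:=\{x\in\R^n:\sum x_i=0\}$ with the traceless diagonal matrices. Put $B:=Ue^{\fa}$, and write $x(b):=x$ for $b=\nu e^x$, $\nu\in U$. With $\alpha_i:=e_i-e_{i+1}$ and $1\le i\le n-1$, set
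$$f:=\sum_iE_{i+1,i},\qquad \chi(u):=\sum_iu_{i,i+1},\qquad V(x):=\sum_ie^{-\alpha_i\cdot x},\qquad dx:=\prod_i d(\alpha_i\cdot x).$$
The map $\chi:N\to\R$ is a homomorphism, and $\rho\cdot\alpha_i=1$. Put $x^*:=(-x_n,\dots,-x_1)$, so that $\rho\cdot x^*=\rho\cdot x$. Define $w\in G$ by $we_j:=(-1)^{j-1}e_{n+1-j}$. Then
\begin{equation}\label{w}
w^2=\eps I,\qquad e^{-x}w=we^{x^*},\qquad wUw^{-1}=N,\qquad \chi(w\nu w^{-1})=-\sum_i\nu_{i+1,i}.
\end{equation}

A \emph{decorated flag} is a point $A=gN$ of $\cA:=G/N$. We write $e_{[k]}:=e_1\wedge\dots\wedge e_k$ and $A^k:=ge_{[k]}$, and we identify $e_{[n]}$ with $1$. A tuple $(A_1,\dots,A_m)$ is \emph{positive} if
$$A_1^{k_1}\wedge\dots\wedge A_m^{k_m}>0\qquad\text{whenever } k_j\ge0 \text{ and } k_1+\dots+k_m=n .$$
This is an open and $G$-invariant condition. We always set $A_{m+1}:=\eps A_1$. For a positive pair, $\lambda=\lambda(A,A')\in\fa$ is defined by
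$$\lambda_1+\dots+\lambda_k:=\log\big(A^{n-k}\wedge A'^{\,k}\big).$$

Let $A_\infty:=wN$, so that $A_\infty^{n-k}=e_{k+1}\wedge\dots\wedge e_n$. Its stabilizer is $U$, and elements of $B$ multiply each $A_\infty^k$ by a positive number. Let $B_+$ be the set of $b\in B$ such that $(N,bN,A_\infty)$ is positive. This means that the minors of $b$ on the first $l$ columns and $l$ consecutive rows are positive, for all $l$. By Cryer's criterion \cite[th.~2.8]{Pinkus}, all minors of such a matrix are nonnegative, and all $l\times l$ minors on the first $l$ columns are positive. For $b,b'\in B$, the triple $(bN,b'N,A_\infty)$ is positive if and only if $b^{-1}b'\in B_+$.

\begin{lemma}\label{positivity}
\begin{enumerate}
\item Subtuples of positive tuples are positive. The tuple $(A_1,\dots,A_m)$ is positive if and only if $(A_2,\dots,A_m,\eps A_1)$ is.
\item The pair $(A,A_\infty)$ is positive if and only if $A=bN$ with $b\in B$. The map $(g,x)\mapsto(g\eps A_\infty,ge^xN)$ is a diffeomorphism from $G\times\fa$ onto the set of positive pairs, and $\lambda=x$ in these coordinates.
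\item For $m\ge3$, a tuple is positive as soon as the triples $(A_j,A_{j+1},A_m)$, $1\le j\le m-2$, are positive.
\item Insert $A'$ between $A_j$ and $A_{j+1}$ in a tuple with $m\ge2$ entries. The new tuple is positive if and only if the old tuple and $(A_j,A',A_{j+1})$ are both positive.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Some $k_j$ may be zero, and $(-1)^{k(n-k)}\eps^k=1$.

(2) The numbers $(gN)^k\wedge A_\infty^{n-k}$ are the leading principal minors of $g$, so the first claim is the Gauss decomposition. For the second, move the first flag to $\eps A_\infty$. By (1) the other flag is then $\nu e^xN$ for a unique $(\nu,x)\in U\times\fa$, and $\lambda=x$.

(3) We may assume $A_m=A_\infty$. Then $A_j=b_jN$ and $g_j:=b_j^{-1}b_{j+1}\in B_+$, and we may also assume $b_1=I$. We have
$$A_1^{k_1}\wedge\dots\wedge A_{m-1}^{k_{m-1}}=e_{[k_1]}\wedge g_1\big(e_{[k_2]}\wedge g_2(\cdots e_{[k_{m-1}]})\big).$$
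Call $\omega\in\bigwedge^l\R^n$ good if its coordinates are nonnegative and its coordinate on $e_{[l]}$ is positive. If $\omega$ is good and $g\in B_+$, all coordinates of $g\omega$ are positive, so $e_{[k]}\wedge g\omega$ is good for $k+l\le n$. Hence the displayed vector is good, and its product with $A_\infty^{k_m}$ is positive.

(4) Use (1) to put $A_{j+1}$ in last position, and apply (3).
\end{proof}

We fix a $G$-invariant measure $dA$ on $\cA$. Its constant factor will be chosen in Proposition \ref{shape}. On $BN/N$ it is a left Haar measure $db$ of $B$, and so it determines a Haar measure $d\nu$ on $U$ by the first formula below. Let $dg$ be the Haar measure on $G$ obtained from $dA$ and $d\nu$ through the fibration $g\mapsto g\eps A_\infty$. In the coordinates of Lemma \ref{positivity}(2),
\begin{equation}\label{Haar}
d(\nu e^xN)=e^{2\rho\cdot x}\,d\nu\,dx,\qquad dA\,dA'=e^{2\rho\cdot x}\,dg\,dx .
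\end{equation}

\subsection{The potential of a polygon}

By Lemma \ref{positivity}(2) and \eqref{w}, the pair $(N,hN)$ is positive if and only if $h=u_1we^xu_2$ with $u_1,u_2\in N$ and $x\in\fa$. This factorization is unique, and we put
$$\lambda(h):=x=\lambda(N,hN),\qquad W(h):=\chi(u_1)+\chi(u_2).$$
Thus $\exp(\lambda_1(h)+\dots+\lambda_k(h))$ is the lower left $k\times k$ minor of $h$. For $u,u'\in N$, formula \eqref{w} gives
\begin{equation}\label{Wrules}
W(uhu')=\chi(u)+W(h)+\chi(u'),\qquad W(\eps h^{-1})=-W(h),\qquad \lambda(\eps h^{-1})=\lambda(h)^* .
\end{equation}
For a positive tuple with $A_j=g_jN$ and $g_{m+1}:=\eps g_1$, define
$$\cW(A_1,\dots,A_m):=\sum_{j=1}^mW(g_j^{-1}g_{j+1}).$$

\begin{lemma}\label{potential}
The function $\cW$ does not depend on the choice of the $g_j$. It is invariant under $G$ and under the shift of Lemma \ref{positivity}(1), and it vanishes for $m=2$. For a positive triple $(N,hN,hh'N)$,
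\begin{equation}\label{defect}
W(h)+W(h')=W(hh')+\cW(N,hN,hh'N).
\end{equation}
Inserting $A'$ between $A_j$ and $A_{j+1}$ adds $\cW(A_j,A',A_{j+1})$ to $\cW$.
\end{lemma}

\begin{proof}
Replacing $g_j$ by $g_ju$ adds $\chi(u)$ to one term and subtracts it from the next. The invariances are then clear. The case $m=2$ and \eqref{defect} follow from the second rule in \eqref{Wrules}, and the last claim follows from \eqref{defect}.
\end{proof}

For $n=2$ one has $W\left(\begin{smallmatrix}x&0\\z&1/x\end{smallmatrix}\right)=(x+x^{-1})/z$, and iterating \eqref{defect} gives \eqref{HerentId}.

\subsection{Arcs and a change of chart}

The \emph{development} of a continuous path $X$ in $\fa$ with $X_0=0$ is
\begin{equation}\label{dev}
b_r:=\nu_re^{X_r},\qquad\text{where}\quad \dot\nu_r=\nu_r\,e^{X_r}fe^{-X_r},\quad \nu_0=I .
\end{equation}
For smooth $X$ this reads $b^{-1}\dot b=f+\dot X$. The path $(b_s^{-1}b_{s+r})_r$ is the development of $(X_{s+r}-X_s)_r$. On $\bigwedge^l\R^n$, the matrix $e^{X}fe^{-X}$ acts with nonnegative entries and raises one index by one, and every basis vector is reached from $e_{[l]}$ by such moves. The Dyson series of \eqref{dev} therefore shows that $b_r\in B_+$ for $r>0$.

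In particular $B_+$ is not empty. Since $\lambda(be^x)=\lambda(b)+x$, Lemma \ref{positivity}(2) shows that
\begin{equation}\label{extend}
\text{every positive pair has the form $(gN,gbN)$ with $g\in G$ and $b\in B_+$.}
\end{equation}

\begin{definition}
An arc of duration $t$ is a path $\gamma(r)=gb_rN$, $0\le r\le t$, where $g\in G$ and $b$ is a development. We then say that $g$ is a chart of $\gamma$. The set of arcs of duration $t$ with chart $g$ is denoted by $\Omega^t_g$. The shape of an arc is its class modulo $G$, and we put $\Lambda_r:=\lambda(\gamma(0),\gamma(r))$.
\end{definition}

By Lemma \ref{positivity}(3), the values of an arc at increasing times form a positive tuple.

\begin{lemma}\label{gauge}
Let $\gamma(r)=gb_rN$ be an arc, and let $g'=gu_0^{-1}$ with $u_0\in N$. As long as the pair $(\gamma(r),g'A_\infty)$ remains positive, we have $u_0b_r=b'_ru_r$, where $u_r\in N$ and $b'$ is the development of
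$$X'_r:=X_r+\int_0^r\xi_s\,ds,\qquad \xi_r:=\sum_i(u_r)_{i,i+1}\,\alpha_i .$$
The functions $c_i(r):=e^{\alpha_i\cdot X_r}(u_r)_{i,i+1}$ are of class $C^1$, and $\sum_ie^{-\alpha_i\cdot X}\dot c_i=-\frac12|\xi|^2$.
\end{lemma}

\begin{proof}
The Gauss decomposition gives $u_0\nu_r=\nu'_re^{Y_r}\tilde u_r$ with factors of class $C^1$. Put $X':=X+Y$, $b':=\nu'e^{X'}$ and $u:=e^{-X}\tilde ue^{X}$. Then $u_0b=b'u$ and $c_i=\tilde u_{i,i+1}$. Differentiating the decomposition, we find
$$ufu^{-1}=e^{-X'}\nu'^{-1}\dot\nu'e^{X'}+\dot Y+e^{-X}\dot{\tilde u}\tilde u^{-1}e^{X}.$$
The left side is $f+\xi+R$ with $R$ strictly upper triangular. The lower part shows that $b'$ is the development of $X'$. The diagonal gives $\dot Y=\xi$, and the upper part gives $R_{i,i+1}=e^{-\alpha_i\cdot X}\dot c_i$. Finally $0=\operatorname{tr}\big((ufu^{-1})^2\big)=|\xi|^2+2\sum_iR_{i,i+1}$.
\end{proof}

\begin{lemma}\label{charts}
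Let $\gamma$ be an arc of duration $t$, and let $gN=\gamma(0)$. The following are equivalent:
\begin{enumerate}
\item $g$ is a chart of $\gamma$;
\item the triple $(\gamma(0),\gamma(t),gA_\infty)$ is positive;
\item the pair $(\gamma(r),gA_\infty)$ is positive for all $r\in[0,t]$.
\end{enumerate}
Moreover, the concatenation of an arc from $A$ to $A'$ with an arc from $A'$ to $A''$ is an arc if and only if $(A,A',A'')$ is positive.
\end{lemma}

\begin{proof}
(1) implies (2) because $b_t\in B_+$. Next, (2) implies (3) by Lemma \ref{positivity}(4), and (3) implies (1) by Lemma \ref{gauge}.

In the last claim we already know that positivity is necessary. Conversely, by \eqref{extend} there is $g$ with $gN=A$ and $(A,A'',gA_\infty)$ positive. Then $(A,A',A'',gA_\infty)$ is positive. By (2), $g$ is a chart of the first arc. If that arc ends at $gb_sN$, then $gb_s$ is a chart of the second, again by (2). Concatenating the two paths in $\fa$ gives the result.
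\end{proof}

\section{Brownian arcs and the discrete-time Matsumoto--Yor property}

From now on $X$ is a standard Brownian motion in the Euclidean space $\fa$, $b$ is its development, and $P_g^t$ is the law of $(gb_rN)_{r\le t}$.

\begin{proposition}\label{K}
There is a unique $\sigma$-finite measure $\K_A^t$ on the arcs of duration $t$ starting at $A$ such that, whenever $gN=A$,
\begin{equation}\label{defK}
\K_A^t=e^{W(b_t)+\rho\cdot X_t}\,P_g^t\quad\text{on }\Omega_g^t .
\end{equation}
The image of $\K_A^t$ by $h\in G$ is $\K_{hA}^t$.
\end{proposition}

\begin{proof}
By Lemma \ref{charts}(2), the charts of a given arc form an open subset of the coset $A$. So countably many sets $\Omega_g^t$ cover all arcs from $A$. It is enough to check that the measures \eqref{defK} for $g$ and $g'=gu_0^{-1}$ agree on $\Omega^t_g\cap\Omega^t_{g'}$.

We work under $P_g^t$, with the notation of Lemma \ref{gauge}. We have $\chi(u)=\sum_ie^{-\alpha_i\cdot X}c_i=\rho\cdot\xi$ and $|\alpha_i|^2=2$. It\^o's formula gives
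$$d\chi(u_r)=-\xi_r\cdot dX_r+\rho\cdot\xi_r\,dr-\tfrac12|\xi_r|^2dr .$$
Hence
$$\mathcal{E}_r:=\exp\Big(-\int_0^r\xi\cdot dX-\frac12\int_0^r|\xi|^2\Big)=\exp\big(\chi(u_r)-\chi(u_0)-\rho\cdot(X'_r-X_r)\big).$$
Let $D$ be the open set of flags that form a positive pair with both $gA_\infty$ and $g'A_\infty$. Exhaust $D$ by relatively compact open sets $D_j\ni A$, and let $\zeta_j$ be the exit time of $\gamma$ from $D_j$. Since $u_r$ is a continuous function of $\gamma(r)\in D$, the drift $\xi$ is bounded up to time $\zeta_j$. By Girsanov's theorem, under $\mathcal{E}_{t\wedge\zeta_j}P_g^t$ the process $X'$ is a Brownian motion up to $\zeta_j$. As $\gamma(r)=g'b'_rN$, we get $P^t_{g'}=\mathcal{E}_tP^t_g$ on $\{\zeta_j>t\}$. These events increase to $\Omega^t_g\cap\Omega^t_{g'}$. Finally $W(b'_t)=W(b_t)+\chi(u_0)-\chi(u_t)$ by \eqref{Wrules}, so the two measures agree. Equivariance follows from uniqueness.
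\end{proof}

\begin{proposition}\label{CK}
The measure $\K_A^{s+t}$ is the image under concatenation of
$$\mathbf{1}_{\{(A,A',A'')\text{ positive}\}}\;e^{-\cW(A,A',A'')}\,\K_A^s(d\gamma)\,\K_{A'}^t(d\gamma'),\qquad A':=\gamma(s),\quad A'':=\gamma'(t).$$
\end{proposition}

\begin{proof}
By Lemma \ref{charts} both measures live on arcs, so we may compare them on $\Omega_g^{s+t}$. This set consists of the concatenations of $\gamma\in\Omega_g^s$ with $\gamma'\in\Omega^t_{gb_s}$. By independence of increments, $P_g^{s+t}=P_g^s(d\gamma)P^t_{gb_s}(d\gamma')$. The weights match by \eqref{defect}.
\end{proof}

The Whittaker functions $\psi_k$, the transform $F\mapsto\widehat F$, the functions $\theta_t$ and the kernel $p_t$ are defined in the appendix. For a function $F$ on $\fa$ and a positive pair we write
$$\widetilde F(A,A'):=e^{-\rho\cdot\lambda(A,A')}F(\lambda(A,A')).$$
We also introduce the measure
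$$\Xi(db):=\mathbf{1}_{B_+}(b)\,e^{-W(b)-\rho\cdot x(b)-\rho\cdot\lambda(b)}\,db,$$
and write $F\Xi$ for $F(\lambda(b))\,\Xi(db)$. For $n=2$, $\Xi$ is a multiple of $e^{-(x+1/x)/z}\frac{dx}{x}\frac{dz}{z}$. So under $F\Xi$ the diagonal has a GIG law given the corner.

\begin{proposition}\label{shape}
The constant in $dA$ can be chosen so that the following holds for all $t>0$. There is a $G$-equivariant family of probability measures $\Pi^t_{A,A'}$ on the arcs from $A$ to $A'$, indexed by positive pairs, with these properties.
\begin{enumerate}
\item $\K_A^t=\int\widetilde\theta_t(A,A')\,\Pi^t_{A,A'}\,dA'$, and $\theta_t>0$ almost everywhere.
\item For every $g\in G$, the conditional law of $\gamma$ under $P_g^t$ given $\gamma(t)=A'$ is $\Pi^t_{gN,A'}$.
\item Under the measure on shapes $\fm_t:=\int\theta_t(x)\,\Pi^t_{\eps A_\infty,e^xN}\,dx$, for $0<t_1<\dots<t_p=t$, the vector $(\Lambda_{t_j})$ has density $\theta_{t_1}(x_1)\prod_{j<p}p_{t_{j+1}-t_j}(x_j,x_{j+1})$.
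\item The law of $b_t$ is $\theta_t\Xi$. For $F\in L^1(\psi_0\,dx)$ and $k\in\fa$, we have $\int e^{ik\cdot x(b)}\,d(F\Xi)=\widehat F(k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $A=\eps A_\infty=w^{-1}N$. An arc from $A$ is determined by its shape and by the element $\nu\in U$ such that $\gamma(t)=\nu e^{\Lambda_t}N$. The measure $e^{-\rho\cdot\Lambda_t}\K_A^t$ is $U$-invariant. By Lemma \ref{quotient} it equals $d\nu\otimes\fm_t$ for a $\sigma$-finite measure $\fm_t$ on shapes. We will see that this is the measure in (3).

We first apply Proposition \ref{CK}. Let the first arc end at $A'=b'N$, with $b'=\nu e^x$ and $x=\Lambda_s$. The triple $(A,A',A'')$ is positive exactly when $(A',A'',A_\infty)$ is, that is, when $b'$ is a chart of the second arc. That arc is then $b'b_rN$, where
\begin{equation}\label{recon}
b'b_r=\bar\nu_re^{\Lambda_{s+r}},\qquad \Lambda_{s+r}=x+X_r,\qquad \dot{\bar\nu}_r=\bar\nu_r\,e^{\Lambda_{s+r}}fe^{-\Lambda_{s+r}} .
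\end{equation}
By \eqref{w}, $W(wb'b_r)=-\sum_i(\bar\nu_r)_{i+1,i}$, and the derivative of this quantity is $-V(x+X_r)$. So \eqref{defect} gives
$$\cW(A,A',A'')=W(b_t)+\int_0^tV(x+X_r)\,dr .$$
Combining this with \eqref{defK}, we obtain a Feynman--Kac description. The measure $\fm_{s+t}$ is obtained from $\fm_s$ by continuing $\Lambda$ as a Brownian motion, with the weight $\exp(-\int_s^{s+t}V(\Lambda_r)\,dr)$.

Next, by \eqref{defK} and Lemma \ref{charts}, $P^t_{w^{-1}}=\omega(\gamma(t))\,\K_A^t$. Here $\omega(w^{-1}bN):=e^{-W(b)-\rho\cdot x(b)}$ for $b\in B_+$, and $\omega:=0$ elsewhere. Therefore the shape of the Brownian arc has law $\phi(\Lambda_t)\,\fm_t$, where
$$\phi(x):=e^{\rho\cdot x}\int_U\omega(\nu e^xN)\,d\nu\in(0,\infty].$$
The function $\phi$ does not depend on $t$, and it is positive by \eqref{extend}. By Theorem \ref{OConnell}, $\lambda(b_t)$ has a density. So $\Lambda_t$ has a finite density $h_t$ under $\fm_t$. Comparing the two expressions for the density of $(\lambda(b_s),\lambda(b_{s+t}))$, we get
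$$h_s(x)\,p_t(x,y)\,\phi(y)=\theta_s(x)\,p_t(x,y)\,\psi_0(y)\quad\text{a.e.}$$
Since $p_t>0$, there is a constant $c\in(0,\infty)$ with $\phi=c\psi_0$ and $h_s=\theta_s/c$ for all $s$. We rescale $dA$ so that $c=1$. The Feynman--Kac description then gives the density in (3), and it shows that $\theta_t>0$ a.e.

Let $\Pi^t_{A,A'}$ be the law of the arc from $A$ to $A'$ whose shape has law $\fm_t(\,\cdot\mid\Lambda_t=\lambda(A,A'))$. This arc is well defined by Lemma \ref{positivity}(2). Then (3) holds, and (1) follows from \eqref{Haar} and equivariance. The density of $P_g^t$ with respect to $\K^t_{gN}$ is a function of $\gamma(t)$ alone. This gives (2) and the law of $b_t$. Finally, by Theorem \ref{OConnell},
$$\int e^{ik\cdot x(b)}\,d(F\Xi)=\E\big[(F/\theta_t)(\lambda(b_t))\,e^{ik\cdot X_t}\big]=\int F\psi_k\,dx .\qedhere$$
\end{proof}

We call $\Pi^t_{A,A'}$ the \emph{Brownian bridge} from $A$ to $A'$. By (2), it is the same in every chart. Taking $F=\theta_t$ in (4), we get $\widehat\theta_t(k)=e^{-t|k|^2/2}$.

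For nonnegative $F$ and $F'$, we define $F\star F'$ by
$$\widetilde{F\star F'}(A,A''):=\int_{(A,A',A'')\text{ positive}}e^{-\cW(A,A',A'')}\,\widetilde F(A,A')\,\widetilde{F'}(A',A'')\,dA' .$$
This makes sense because the right side is $G$-invariant. The first identity below says that the class of GIG-type laws is preserved along a random walk on $B$. For $n=2$ this is the mechanism of \cite[section 3]{Herent}. In general it is a form of the geometric Littlewood--Richardson rule of \cite{Chhaibi}.

\begin{proposition}\label{MY}
For nonnegative $F,F'\in L^1(\psi_0\,dx)$,
$$(F\Xi)*(F'\Xi)=(F\star F')\,\Xi,\qquad \widehat{F\star F'}=\widehat F\,\widehat{F'} .$$
The norms of $F\star F'$ and $F'\star F$ in $L^2(dx)$ are at most $\|F\|_2\,\widehat{F'}(0)$.
\end{proposition}

\begin{proof}
By Lemma \ref{positivity}, both $b$ and $b^{-1}b''$ lie in $B_+$ if and only if $(N,bN,b''N,A_\infty)$ is positive. This holds if and only if $b''\in B_+$ and $(N,bN,b''N)$ is positive. Also, when $b''\in B_+$, every $A'$ with $(N,A',b''N)$ positive has the form $bN$. The first identity now follows from \eqref{defect}, the left invariance of $db$ and the additivity of $x(\cdot)$. The second follows from Proposition \ref{shape}(4).

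Put $T(F,F',F''):=\int(F\star F')(x)F''(x^*)\,dx$. By \eqref{Haar}, this is the mass of the quotient by $G$ of the measure
$$e^{-\cW}\,\widetilde F(A,A')\,\widetilde{F'}(A',A'')\,\widetilde{F''}(A'',\eps A)\,dA\,dA'\,dA''$$
on positive triples. So $T$ is invariant under cyclic permutations of its arguments. Moreover $T(F,F',\psi_0)=\widehat F(0)\widehat{F'}(0)$. By the Cauchy--Schwarz inequality,
$$T(F,F',F'')^2\le T(F^2/\psi_0,F',\psi_0)\;T(\psi_0,F',F''^2/\psi_0)=\|F\|_2^2\,\widehat{F'}(0)^2\,\|F''\|_2^2 .$$
Both bounds follow, since $T(F',F,F'')=T(F'',F',F)$.
\end{proof}

\section{Construction and characterization of the measure}

\begin{definition}
A closed convex curve is a continuous map $\gamma:\R\to\cA$ with $\gamma(t+\beta)=\eps\gamma(t)$, whose restriction to every compact interval of length less than $\beta$ is an arc. The set of these curves is denoted by $\cC_\beta$.
\end{definition}

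The smooth elements of $\cC_\beta/G$ correspond exactly to the operators of $\mathcal{L}_\beta$, and in a chart the path $X$ is the one in \eqref{Miura}. This is checked in Lemma \ref{smooth}. The next definition is the meaning we give to \eqref{formal}.

\begin{definition}
A measure $\mu$ on $\cC_\beta$ is a Schwarzian measure if the following two conditions hold whenever $s<t<s+\beta$.
\begin{enumerate}
\item The image of $\mu$ by $(\gamma(s),\gamma(t))$ has an a.e.\ finite density with respect to $dA\,dA'$.
\item Given $\gamma|_{[t,s+\beta]}$, the arc $\gamma|_{[s,t]}$ has law $\Pi^{t-s}_{\gamma(s),\gamma(t)}$.
\end{enumerate}
\end{definition}

Let $m\ge2$ and $t_1<\dots<t_m<t_{m+1}:=t_1+\beta$, and put $\tau_j:=t_{j+1}-t_j$. We define
\begin{equation}\label{loop}
\widetilde\cM_\beta:=\int_{(A_1,\dots,A_m)\text{ positive}}e^{-\cW(A_1,\dots,A_m)}\bigotimes_{j=1}^m\Big(\widetilde\theta_{\tau_j}(A_j,A_{j+1})\,\Pi^{\tau_j}_{A_j,A_{j+1}}\Big)\,dA_1\cdots dA_m .
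\end{equation}
Here the $j$-th arc is placed on $[t_j,t_{j+1}]$, and the path is extended by $\gamma(t+\beta)=\eps\gamma(t)$.

\begin{theorem}\label{existence}
The measure $\widetilde\cM_\beta$ does not depend on $m$ or on the times $t_j$. It is a Schwarzian measure on $\cC_\beta$. It is invariant under $G$ and under the rotations $\gamma\mapsto\gamma(\cdot+a)$.
\end{theorem}

\begin{proof}
Take a path built from arcs along a positive polygon. By Lemma \ref{positivity}(4), the polygon remains positive when further points of the path are inserted. Given an interval of length less than $\beta$, insert its endpoints and concatenate the pieces one at a time by Lemma \ref{charts}. The path is an arc on that interval, so it lies in $\cC_\beta$.

By Lemmas \ref{positivity}(1) and \ref{potential}, and because $\eps I\in G$, formula \eqref{loop} is unchanged when $(t_1,\dots,t_m)$ is replaced by $(t_2,\dots,t_{m+1})$. It therefore depends only on the set $\{t_j\}\subset\R/\beta\mathbb{Z}$. Disintegrating Proposition \ref{CK} with respect to $A''$, we obtain for almost every positive pair $(A,A'')$
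\begin{equation}\label{CK2}
\widetilde\theta_{s+t}(A,A'')\,\Pi^{s+t}_{A,A''}=\int_{(A,A',A'')\text{ positive}}e^{-\cW}\,\widetilde\theta_s(A,A')\,\widetilde\theta_t(A',A'')\;\Pi^s_{A,A'}\otimes\Pi^t_{A',A''}\,dA' .
\end{equation}
Substitute this for one factor of \eqref{loop}. By Lemma \ref{positivity}(4) the two positivity conditions merge into one, and by Lemma \ref{potential} so do the two potentials. Thus \eqref{loop} is unchanged when a time is added. Any two finite sets of times have a common refinement, which proves the first claim.

Invariance under rotations follows, and invariance under $G$ is visible in \eqref{loop}. The formula with the two times $s$ and $t$ shows that $\widetilde\cM_\beta$ is a Schwarzian measure.
\end{proof}

\begin{rem}
Each factor $\widetilde\theta\,\Pi\,dA$ in \eqref{loop} is the measure $\K$, which is given by the Wiener measure through \eqref{defK}. So $\widetilde\cM_\beta$ does not depend on the constant in $dA$, and no normalization depending on $\beta$ has been chosen.
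\end{rem}

No symmetry is assumed in the converse.

\begin{theorem}\label{uniqueness}
Every Schwarzian measure on $\cC_\beta$ is a constant multiple of $\widetilde\cM_\beta$.
\end{theorem}

\begin{proof}
Let $\mu$ be a Schwarzian measure. Apply the definition to $[s,t]$ and to $[t,s+\beta]$. Given $(\gamma(s),\gamma(t))$, the two arcs are independent bridges. The same holds under $\widetilde\cM_\beta$, whose two-point density is a.e.\ positive on positive pairs. Hence $\mu=F_{s,t}(\gamma(s),\gamma(t))\,\widetilde\cM_\beta$ for some a.e.\ finite function $F_{s,t}$.

Fix $t_1<t_2<t_3<t_4<t_1+\beta$. By \eqref{loop} with $m=4$,
$$F_{t_1,t_2}(A_1,A_2)=F_{t_3,t_4}(A_3,A_4)\quad\text{for almost every positive }(A_1,A_2,A_3,A_4).$$
Write a positive pair as $(gN,gbN)$, as in \eqref{extend}. It extends to the positive quadruple $(gN,gbN,gb^2N,gA_\infty)$. Positivity is an open condition, so by Fubini's theorem $F_{t_1,t_2}$ is a.e.\ constant near every positive pair. The set of positive pairs is diffeomorphic to $G\times\fa$, which is connected. Hence $F_{t_1,t_2}$ is a.e.\ constant.
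\end{proof}

\section{A reconstruction theorem and the partition function}

By Lemma \ref{positivity}(2), the pair $(\gamma(0),\gamma(t))$ trivializes the action of $G$ on $\cC_\beta$. Let $\cM_\beta$ be the quotient of $\widetilde\cM_\beta$ by $dg$, in the sense of Lemma \ref{quotient}. We use \eqref{loop} with $m=2$, together with \eqref{Haar} and $\theta_t(x^*)=\theta_t(x)$. For $0<t<\beta$ this gives
\begin{equation}\label{two}
\cM_\beta=\int_\fa\theta_t(x)\,\theta_{\beta-t}(x)\;\Pi^t_{\eps A_\infty,e^xN}\otimes\Pi^{\beta-t}_{e^xN,A_\infty}\,dx .
\end{equation}
As in \cite[section 6]{Herent}, the whole path can be recovered from its corner minors.

\begin{theorem}\label{reconstruction}
The class of $\gamma\in\cC_\beta$ is determined by $(\Lambda_t)_{0<t<\beta}$. More precisely, if $\gamma(0)=\eps A_\infty$, then
$$\gamma(t)=\nu_te^{\Lambda_t}N,\qquad\dot\nu_t=\nu_t\sum_ie^{-\alpha_i\cdot\Lambda_t}E_{i+1,i}\qquad(0<t<\beta).$$
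Under $\cM_\beta$, for $0<t_1<\dots<t_p<\beta$, the vector $(\Lambda_{t_j})$ has density
$$\theta_{t_1}(x_1)\prod_{j<p}p_{t_{j+1}-t_j}(x_j,x_{j+1})\;\theta_{\beta-t_p}(x_p).$$
\end{theorem}

\begin{proof}
The differential equation is \eqref{recon}, which holds for every arc starting at $\eps A_\infty$. It determines $\nu$ up to left multiplication by an element of $U$. The density follows from \eqref{two} and Proposition \ref{shape}(3).
\end{proof}

\begin{theorem}[Partition function]\label{partition}
The measure $\cM_\beta$ is finite, with total mass
$$\mathcal{Z}(\beta)=\frac{1!\,2!\cdots(n-1)!}{\sqrt n\,(2\pi)^{(n-1)/2}}\;\beta^{-\frac{n^2-1}{2}}\exp\Big(\frac{\pi^2n(n^2-1)}{6\beta}\Big).$$
\end{theorem}

\begin{proof}
By \eqref{two}, $\mathcal{Z}(\beta)=\int\theta_t\theta_{\beta-t}\,dx$. Insert the definition \eqref{theta} of $\theta_{\beta-t}$. Fubini's theorem applies because $|\psi_k|\le\psi_0$ and $\int\theta_t\psi_0\,dx=1$. Since $\widehat\theta_t(k)=e^{-t|k|^2/2}$, we find
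$$\mathcal{Z}(\beta)=\int_\fa e^{-\beta|k|^2/2}\,\varsigma(dk).$$
Let $D(k):=\prod_{a<b}(k_a-k_b)$, a harmonic polynomial of degree $d:=n(n-1)/2$. Weyl's denominator formula reads
$$\prod_{a<b}2\sinh\pi(k_a-k_b)=\sum_{\sigma\in S_n}\operatorname{sgn}(\sigma)\,e^{2\pi(\sigma\rho)\cdot k},$$
and the $n!$ terms contribute equally to the integral. The measure $dk_1\cdots dk_{n-1}$ is $n^{-1/2}$ times the Euclidean measure of $\fa$. Completing the square and using the mean value property of $D$, we get
\begin{align*}
\mathcal{Z}(\beta)&=(2\pi)^{-(n-1)-d}\int D(k)\,e^{2\pi\rho\cdot k-\beta|k|^2/2}\,dk_1\cdots dk_{n-1}\\
&=(2\pi)^{-(n-1)-d}\,n^{-1/2}\Big(\frac{2\pi}{\beta}\Big)^{\frac{n-1}{2}}D\Big(\frac{2\pi\rho}{\beta}\Big)\,e^{2\pi^2|\rho|^2/\beta}.
\end{align*}
It remains to use $D(\rho)=\prod_{j<n}j!$ and $|\rho|^2=n(n^2-1)/12$.
\end{proof}

\section{Correlation functions}

A \emph{Wilson line} is an observable $O(\lambda(\gamma(s),\gamma(t)))$. By Lemma \ref{positivity}(2), these are all the $G$-invariant functions of two points of the curve. The \emph{fundamental line} of weight $\ell>0$ corresponds to $O(x)=e^{-\ell x_1}$. On a smooth curve with $v:=\gamma^1$, it equals
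$$\det\big(v(s),v'(s),\dots,v^{(n-2)}(s),v(t)\big)^{-\ell}.$$

Let $I_j=[s_j,t_j]\subset[0,\beta)$, $1\le j\le p$, be distinct intervals, any two of which are nested or have disjoint interiors. Equivalently, the chords $(s_j,t_j)$ of the disk do not cross. Put $I_0:=[0,\beta]$, and for $j\ge1$ let $I_{\mathsf p(j)}$ be the smallest interval of the family that strictly contains $I_j$. The chords cut the disk into $p+1$ faces, whose lengths along the circle are
$$\tau_j:=|I_j|-\sum_{\mathsf p(l)=j}|I_l|,\qquad 0\le j\le p .$$
We assume that all $\tau_j$ are positive. This is automatic when the endpoints are distinct.

\begin{theorem}\label{correlations}
Let $O_j\ge0$ satisfy $\int O_j\psi_0^2\,dx<\infty$, and put $\langle O\rangle(k,k'):=\int O\,\psi_k\psi_{-k'}\,dx$. Then
\begin{equation}\label{corr}
\int\prod_{j=1}^pO_j\big(\lambda(\gamma(s_j),\gamma(t_j))\big)\,d\cM_\beta=\int_{\fa^{p+1}}\prod_{j=1}^p\langle O_j\rangle\big(k^{(\mathsf p(j))},k^{(j)}\big)\prod_{j=0}^pe^{-\tau_j|k^{(j)}|^2/2}\,\varsigma(dk^{(j)}),
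\end{equation}
and the right side converges absolutely. The fundamental line of weight $\ell$ satisfies the assumption, and for it
\begin{equation}\label{vertex}
\langle O\rangle(k,k')=\frac1{\Gamma(\ell)}\prod_{a,b=1}^n\Gamma\Big(\frac\ell n+ik_a-ik'_b\Big).
\end{equation}
\end{theorem}

\begin{proof}
The functions $\langle O_j\rangle$ are bounded and the density of $\varsigma$ grows at most exponentially. This gives absolute convergence.

For a nonnegative function $\Phi$ of the shape of an arc of duration $t$, put $[\Phi](x):=\theta_t(x)\,\Pi^t_{A,A'}(\Phi)$, where $\lambda(A,A')=x$. Then $[1]=\theta_t$ and $[O(\Lambda_t)\Phi]=O\,[\Phi]$. If $\Phi$ and $\Phi'$ are evaluated on consecutive arcs, \eqref{CK2} gives $[\Phi\otimes\Phi']=[\Phi]\star[\Phi']$.

For $j\ge1$, let $\Phi_j$ be the product of the lines strictly inside $I_j$, viewed as a function of $\gamma|_{I_j}$, and let $F_j:=[\Phi_j]$. Then $F_j$ is a $\star$-product of the functions $O_lF_l$ with $\mathsf p(l)=j$ and of functions $\theta_\tau$, one for each gap. The lengths of the gaps add up to $\tau_j>0$.

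We show by induction, starting from the innermost intervals, that $F_j\le C\psi_0$ for some constant $C$. The induction hypothesis gives $O_lF_l\in L^1(\psi_0\,dx)$. At least one factor is some $\theta_\tau\in L^2$. By Proposition \ref{MY}, $F_j$ lies in $L^1(\psi_0\,dx)\cap L^2$, and
\begin{equation}\label{rec1}
\widehat F_j(k)=e^{-\tau_j|k|^2/2}\prod_{\mathsf p(l)=j}\widehat{O_lF_l}(k).
\end{equation}
The last product is bounded, so $\widehat F_j\in L^1(\varsigma)$. By Theorem \ref{Plancherel}, $F_j=\int\widehat F_j(k)\psi_{-k}\,\varsigma(dk)\le C\psi_0$, which closes the induction. Fubini's theorem now gives
\begin{equation}\label{rec2}
\widehat{O_jF_j}(k)=\int\langle O_j\rangle(k,k')\,\widehat F_j(k')\,\varsigma(dk').
\end{equation}

Choose $t$ with $\max t_j<t<\beta$. Let $\Phi$ be the product of all the lines, viewed as a function of $\gamma|_{[0,t]}$, and let $F:=[\Phi]$. By \eqref{two} and \eqref{theta}, the left side of \eqref{corr} is
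$$\int F\,\theta_{\beta-t}\,dx=\int\widehat F(k)\,e^{-(\beta-t)|k|^2/2}\,\varsigma(dk)=\int e^{-\tau_0|k|^2/2}\prod_{\mathsf p(l)=0}\widehat{O_lF_l}(k)\,\varsigma(dk).$$
Substituting \eqref{rec2} and \eqref{rec1} repeatedly yields \eqref{corr}.

For \eqref{vertex}, write the variable in \eqref{Stade} as $x+c(1,\dots,1)$ with $x\in\fa$. Lebesgue measure becomes $dx\,dc$, and the two Whittaker functions do not depend on $c$. We conclude with $\int_\R\exp(\ell c-e^{x_1+c})\,dc=\Gamma(\ell)e^{-\ell x_1}$. The case $k=k'=0$ gives the integrability assumption.
\end{proof}

For $n=2$ we have $\cA=\R^2\setminus\{0\}$. The elements of $\cC_\beta$ are the curves
$$\gamma(\beta t)=\big(\pi\varphi'(t)/\beta\big)^{-1/2}\big(\cos\pi\varphi(t),\,\sin\pi\varphi(t)\big),$$
where $\varphi$ is a lift of an increasing $C^1$-diffeomorphism of $\mathbb{T}=\R/\mathbb{Z}$. So $\cC_\beta/G=\mathrm{Diff}^1(\mathbb{T})/PSL_2(\R)$.

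\begin{cor}\label{rankone}
For $n=2$, the measure $2\pi^2\cM_\beta$ is the Schwarzian measure of \cite{BLW} with $\sigma^2=2\beta$.
\end{cor}

\begin{proof}
The cross-ratio $\mathcal{O}(s,t):=\pi\sqrt{\varphi'(s)\varphi'(t)}/\sin\pi(\varphi(t)-\varphi(s))$ is $\beta$ times the fundamental line of weight $1$ between $\beta s$ and $\beta t$. On even functions, $\varsigma$ acts as $(2\pi^2)^{-1}\,2k\sinh(2\pi k)\,dk$ on $\R_+$. Hence the joint moments of $\mathcal{O}(0,t_1),\dots,\mathcal{O}(0,t_p)$ under $2\pi^2\cM_\beta$, given by \eqref{corr} and \eqref{vertex}, coincide with those computed in \cite[th.~1]{Losev} for the measure of \cite{BLW}. It is also shown in \cite{Losev} that $\exp(8\mathcal{O}(s,t)/\sigma^2)$ is integrable for that measure, so these moments determine the joint law. By Theorem \ref{reconstruction}, the process $\mathcal{O}(0,\cdot)$ determines the class of the curve.
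\end{proof}

\section{Smooth curves and the minimum of the action}

Let $L\in\mathcal{L}_\beta$, and let the coordinates of $v:\R\to\R^n$ be a basis of solutions with Wronskian $1$. The matrix $\mathbf{g}:=(v,v',\dots,v^{(n-1)})$ satisfies $\mathbf{g}^{-1}\dot{\mathbf{g}}=f+Q$. Here $Q$ is strictly upper triangular and $\operatorname{tr}\big((f+Q)^2\big)=-2q$.

For $\delta>0$, conjugation by $\delta^\rho$ multiplies $E_{ij}$ by $\delta^{j-i}$. So $y(r):=\delta^{\rho}\mathbf{g}(s)^{-1}\mathbf{g}(s+\delta r)\delta^{-\rho}$ solves $\dot y=y\,(f+O(\delta^2))$, and $y(1)=e^f+O(\delta^2)$ uniformly in $s$. Since $e^f\in B_+$, the matrix $h:=\mathbf{g}(s)^{-1}\mathbf{g}(s+\delta)$ defines a positive pair $(N,hN)$ for small $\delta$, and
\begin{equation}\label{short}
\lambda(h)=2\rho\log\delta+\lambda(e^f)+O(\delta^2),\qquad W(h)=\delta^{-1}W(e^f)+O(\delta).
\end{equation}

\begin{lemma}\label{smooth}
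The map $L\mapsto\gamma:=\mathbf{g}N$ is a bijection from $\mathcal{L}_\beta$ onto the set of classes of smooth curves in $\cC_\beta$. In any chart, $L=(\partial-\dot X_n)\cdots(\partial-\dot X_1)$.
\end{lemma}

\begin{proof}
Let $L\in\mathcal{L}_\beta$ and $0<t-s<\beta$. No nonzero solution vanishes to order $n-k$ at $s$ and to order $k$ at $t$, so $\gamma^{n-k}(s)\wedge\gamma^k(t)\ne0$. This number is positive for $t$ near $s$, hence for all such $t$. Choose $g$ with $gA_\infty=\gamma(r)$ for some $r\in(t,s+\beta)$. On $[s,t]$ we can write $g^{-1}\mathbf{g}=bu$ with $b\in B$ and $u\in N$. Then
\begin{equation}\label{frenet}
u(f+Q)u^{-1}=b^{-1}\dot b+\dot uu^{-1}.
\end{equation}
The lower part gives $b^{-1}\dot b=f+\dot X$ with $X:=x(b)$. So $\gamma|_{[s,t]}$ is an arc.

Conversely, let $\gamma\in\cC_\beta$ be smooth. In a chart, the columns $v_j$ of $gb$ satisfy $(\partial-\dot X_j)v_j=v_{j+1}$, with $v_{n+1}=0$. Hence $v:=\gamma^1$ satisfies $\gamma^k=v\wedge\dots\wedge v^{(k-1)}$. Its coordinates are therefore a basis of solutions of a unique operator \eqref{L}, which has the stated factorization. Positivity of the tuples $(\gamma(t_1),\dots,\gamma(t_m))$ shows that no nonzero solution has $n$ zeros in a period.
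\end{proof}

Let $\kappa:=\pi/\beta$ and $L^0:=\prod_{j=1}^n(\partial-2i\kappa\rho_j)$. Its solutions are the homogeneous polynomials of degree $n-1$ in $(\cos\kappa t,\sin\kappa t)$. So $L^0\in\mathcal{L}_\beta$, its curve is the rational normal curve, and $q^0=2\kappa^2|\rho|^2$. The next result is known for $n=2$, see \cite{Schwartz}.

\begin{theorem}\label{energy}
For every $L\in\mathcal{L}_\beta$,
$$\int_0^\beta q(t)\,dt\le\frac{\pi^2n(n^2-1)}{6\beta},$$
with equality if and only if $L=L^0$.
\end{theorem}

\begin{proof}
Normalize $\mathbf{g}(0)=w^{-1}$. On $(0,\beta)$ we have $\mathbf{g}=\nu e^{\Lambda}u$. Taking the trace of the square in \eqref{frenet} gives $-q=\frac12|\dot\Lambda|^2+\frac{d}{dt}\chi(u)$. Put $H(t):=W(\mathbf{g}(0)^{-1}\mathbf{g}(t))$. By \eqref{w}, $H=\chi(u)-\sum_i\nu_{i+1,i}$, and so
\begin{equation}\label{Toda}
-q=\tfrac12|\dot\Lambda|^2+V(\Lambda)+\dot H .
\end{equation}

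For $L^0$ we compute $\Lambda^0$ with the basis $y_j=\cos^{n-j}(\kappa t)\,(\kappa^{-1}\sin\kappa t)^{j-1}/(j-1)!$, for which $\gamma(0)=N$. The number $\exp(\Lambda^0_1+\dots+\Lambda^0_k)$ is the Wronskian of $y_{n-k+1},\dots,y_n$. The change of variable $z=\kappa^{-1}\tan\kappa t$ reduces it to a Wronskian of monomials, and it equals
$$\Big(\frac{\sin\kappa t}{\kappa}\Big)^{k(n-k)}\;\prod_{j=0}^{k-1}\frac{j!}{(n-k+j)!}.$$
Therefore $e^{-\alpha_k\cdot\Lambda^0}=k(n-k)\kappa^2/\sin^2\kappa t$ and $\dot\Lambda^0=2\kappa\rho\cot\kappa t$. Since $\sum_kk(n-k)\alpha_k=2\rho$, this gives $\ddot\Lambda^0=\nabla V(\Lambda^0)$.

Put $\eta:=\Lambda-\Lambda^0$. Subtracting the identities \eqref{Toda} for $L$ and $L^0$, we obtain
$$q^0-q=\tfrac12|\dot\eta|^2+\big[V(\Lambda^0+\eta)-V(\Lambda^0)-\nabla V(\Lambda^0)\cdot\eta\big]+\frac{d}{dt}\big(\dot\Lambda^0\cdot\eta+H-H^0\big).$$
The bracket is nonnegative because $V$ is convex. By \eqref{short}, $\eta=O(t^2)$ and $H-H^0=O(t)$ as $t\to0$. The same estimates hold in terms of $\beta-t$ as $t\to\beta$, by \eqref{Wrules} and the identity $\eps(\mathbf{g}(0)^{-1}\mathbf{g}(t))^{-1}=\mathbf{g}(t)^{-1}\mathbf{g}(\beta)$. So the boundary terms vanish, and
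$$\int_0^\beta(q^0-q)\,dt\ge\frac12\int_0^\beta|\dot\eta|^2\,dt .$$
This proves the inequality. Equality forces $\dot\Lambda=\dot\Lambda^0$, and then $L=L^0$ by the factorization in Lemma \ref{smooth}.
\end{proof}

\section{Appendix}

For $k\in\fa$ and $x\in\R^n$, the Whittaker function is given by Givental's integral \cite{Givental}
$$\psi_k(x):=\int\exp\Big(i\sum_{l=1}^nk_l(S_l-S_{l-1})-\sum_{1\le j\le l<n}\big(e^{T_{l,j}-T_{l+1,j}}+e^{T_{l+1,j+1}-T_{l,j}}\big)\Big)\prod_{1\le j\le l<n}dT_{l,j},$$
where $T_{n,j}:=x_j$, $S_l:=\sum_jT_{l,j}$ and $S_0:=0$. The formula shows that $|\psi_k|\le\psi_0$ and $\overline{\psi_k(x)}=\psi_{-k}(x)=\psi_k(x^*)$. It also shows that $\psi_k$ is invariant under translation by multiples of $(1,\dots,1)$. On $\fa$ we put
$$\varsigma(dk):=\frac{1}{(2\pi)^{n-1}n!}\prod_{a<b}\frac{(k_a-k_b)\sinh\pi(k_a-k_b)}{\pi}\;dk_1\cdots dk_{n-1},$$
\begin{equation}\label{theta}
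\widehat F(k):=\int_\fa F\psi_k\,dx,\qquad\theta_t(x):=\int_\fa e^{-t|k|^2/2}\,\psi_k(x)\,\varsigma(dk).
\end{equation}
The measure $\varsigma$ is even, so $\theta_t(x^*)=\theta_t(x)$. We denote by $p_t(x,y)>0$ the kernel of $\exp t(\frac12\Delta-V)$ on $\fa$ with respect to $dy$.

The next two theorems are stated in the literature for $GL_n$. The versions below follow by separating the centre of mass.

\begin{theorem}[O'Connell {\cite[th.~3.1]{OC}}]\label{OConnell}
Let $b$ be the development of a standard Brownian motion $X$ in $\fa$. Then $(\lambda(b_t))_{t>0}$ is a Markov process with transition density $p_t(x,y)\psi_0(y)/\psi_0(x)$. The variable $\lambda(b_t)$ has density $\theta_t\psi_0$, and
$$\E\big[e^{ik\cdot X_t}\mid\lambda(b_t)=x\big]=\psi_k(x)/\psi_0(x).$$
\end{theorem}

In \cite{OC} the corner minors of $b_t$ appear through their Dyson series, as integrals over non-intersecting paths. The coordinates of $X$ are numbered there in the reverse order, which does not matter because $\psi_k$ is symmetric in $k$.

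\begin{theorem}[Plancherel formula \cite{STS,Kozlowski}]\label{Plancherel}
The map $F\mapsto\widehat F$, defined on $L^1(\psi_0\,dx)\cap L^2(dx)$, extends to an isometry from $L^2(dx)$ into $L^2(\varsigma)$. Consequently $\theta_t\in L^2(dx)$, and $F=\int\widehat F(k)\psi_{-k}\,\varsigma(dk)$ a.e.\ whenever $F\in L^1(\psi_0\,dx)\cap L^2(dx)$ and $\widehat F\in L^1(\varsigma)$.
\end{theorem}

\begin{theorem}[Stade \cite{Stade}, see also \cite{OSZ}]
For $\ell>0$ and $k,k'\in\fa$,
\begin{equation}\label{Stade}
\int_{\R^n}\exp\Big(\frac\ell n\sum_jx_j-e^{x_1}\Big)\,\psi_k(x)\,\psi_{-k'}(x)\,dx_1\cdots dx_n=\prod_{a,b=1}^n\Gamma\Big(\frac\ell n+ik_a-ik'_b\Big).
\end{equation}
\end{theorem}

The last lemma is standard.

\begin{lemma}\label{quotient}
Let a unimodular Lie group $H$ act on a standard Borel space $E$ that is equivariantly isomorphic to $H\times(E/H)$. Let $\mu$ be a $\sigma$-finite invariant measure on $E$. There is a unique measure $\bar\mu$ on $E/H$ such that
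$$\int\Phi\,d\mu=\int\bar\mu(d\bar e)\int_H\Phi(he)\,dh\qquad\text{for all }\Phi\ge0 .$$
It is $\sigma$-finite, and $\mu=dh\otimes\bar\mu$ in every trivialization.
\end{lemma}

\begin{proof}
Choose $c\ge0$ on $E$ with $\int c(he)\,dh=1$ for all $e$, and let $\bar\mu$ be the image of $c\mu$. By Fubini's theorem, invariance and unimodularity,
$$\iint c(e)\,\Phi(he)\,dh\,\mu(de)=\iint c(h^{-1}e)\,\Phi(e)\,dh\,\mu(de)=\int\Phi\,d\mu .$$
Taking $\Phi=c\,\mathbf{1}_S$ with $S$ invariant gives uniqueness. Taking $\Phi$ positive and integrable gives $\sigma$-finiteness.
\end{proof}

\end{document}
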